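# Realizing all free homotopy classes in the three-body problem with zero angular momentum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hsiang asked whether every free homotopy class of loops in the shape sphere, with the three binary collisions removed, contains a periodic solution of the Newtonian three-body problem with zero angular momentum. We prove that the answer is yes for a nonempty open set of masses. For small nonzero angular momentum we prove it for all masses; this was previously known only for nearly equal masses. We also show that, when the three Euler rest points spiral, the answer at zero angular momentum can be no only if an overdetermined kind of parabolic orbit exists. The proofs are not computer-assisted.

## 1. Results

Consider the planar Newtonian three-body problem at energy $-1$. By scaling, this covers every negative energy. The equator of the shape sphere consists of the collinear shapes, or *syzygies*. The three binary collisions cut it into arcs labelled $1,2,3$ according to the middle body.

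List the arcs crossed by a collision-free motion and cancel adjacent equal letters. The result is the *word* of the motion, an element of
$$G=\langle 1,2,3\mid 11=22=33=\emptyset\rangle .$$
The words of even length form the fundamental group of the thrice-punctured sphere.

Hsiang and Straume [HS, §7.1] ask which homotopy classes are represented by solutions of zero angular momentum that are periodic modulo rotation. The question goes back to Hsiang in 1996; see [Mo1] for its history and [Mo2] for its place in the field. Problem 4 of [ACS] asks the corresponding questions for periodic, bi-infinite and finite syzygy sequences. Up to cancellation, these concern the following properties.

* **(P1)** Every free homotopy class contains a collision-free solution that is periodic modulo rotation.
* **(P2)** For every sequence $(j_i)\in\{1,2,3\}^{\mathbb Z}$ there is a bounded collision-free solution whose syzygy sequence is a concatenation of finite strings with words $j_i$.
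* **(P3)** Every element of $G$ is the word of a solution that begins and ends in an equilateral triple collision and has no other collision.

The best previous result is due to Moeckel and Montgomery [MM2]. They proved (P1) and (P2) for equal or nearly equal masses and small *nonzero* angular momentum, and left the zero angular momentum case open. At zero angular momentum, particular classes are known to occur, such as that of the figure eight [CM]. To my knowledge, (P1) was not known there for any masses.

**Theorem A.** *There are $\varepsilon_0>0$ and an open set of masses, containing $(\frac12,\frac12,\varepsilon)$ for all $0<\varepsilon<\varepsilon_0$, for which (P1), (P2) and (P3) hold at zero angular momentum.*

**Theorem B.** *For any three positive masses there is $\omega_0>0$ such that (P1) and (P2) hold at every angular momentum $\omega$ with $0<|\omega|<\omega_0$.*

Call a solution of zero energy and zero angular momentum, with binary collisions regularized, *exceptional* if

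* it is completely parabolic as $t\to\pm\infty$, with equilateral limit shape as $t\to-\infty$, and
* it either has a binary collision or has equilateral limit shape as $t\to+\infty$.

The numbers $\chi_k$ in the next theorem are defined in (2) below. For equal masses they all equal $7/5$.

**Theorem C.** *Suppose that $\chi_1,\chi_2,\chi_3>1/8$ and that there is no exceptional solution. Then (P1), (P2) and (P3) hold at zero angular momentum for these masses and all nearby masses.*

Each kind of exception imposes two conditions on a one-parameter family of orbits. I do not prove that exceptions are rare, or that they are absent for equal masses. The equal-mass case at zero angular momentum therefore remains open.

**Method.** For all masses we construct three orbits from equilateral triple collision to equilateral triple collision, with words $1$, $2$ and $3$. To concatenate them, an orbit must pass from collapse back to expansion without changing its word. In [MM2], angular momentum achieves this. At zero angular momentum we instead send the orbit to an Euler ejection, let it come almost to rest, and let it retrace its path.

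The use of spiraling at Euler configurations comes from Devaney [Dv] and Moeckel [M1, M2]. The degree argument is a form of Easton's method of windows [E].

## 2. Preliminaries

### The regularized flow

Let $r^2$ be the moment of inertia. Write the Newtonian potential as $V(s)/r$, where $s$ is the shape, and put $v=r^{1/2}\,dr/dt$. We use McGehee's blow-up and Lemaître's regularization; see [MM1].

The shape sphere is replaced by the unit sphere $\hat S\subset\mathbb R^3$, a four-fold conformal cover. It is branched at the six *vertices* $\pm e_k$, which lie over the binary collisions. The great circle $C_k=\{s_k=0\}$ covers arc $k$, and each open octant maps bijectively to a hemisphere.

The kinetic metric lifts to $f$ times the round metric. The functions $f$ and $fV$ are analytic, $f$ vanishes only at the vertices, and $fV>0$. With $dt=fr^{3/2}d\tau$, the equations at zero angular momentum are
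$$
\begin{aligned}
\dot s&=P,& \tfrac{D}{d\tau}P&=\nabla(fV)-(\tfrac12v^2+r)\nabla f-\tfrac12fvP,\\
\dot r&=fvr,& \dot v&=fV-f(\tfrac12v^2+2r),
\end{aligned}\tag{1}
$$
on the analytic 5-manifold $\frac12|P|^2=fV-f(\frac12v^2+r)$. They extend analytically to $r\le0$.

The reflections $\sigma_k$ in the circles $C_k$ generate a symmetry group $\Gamma$, whose even elements are the deck transformations. Time reversal is $R(s,P,v,r)=(s,-P,-v,r)$. Put $R_0=R$ and $R_j=\sigma_jR$.

The fixed set of $\sigma_k$ is invariant and consists of collinear motions. All other orbits therefore cross $C_k$ transversally.

Orbits in $\{r=0\}$ represent the solutions of zero energy and zero angular momentum, modulo rotation and scaling. On this set $\dot v=\frac12|P|^2$ and $V\ge v^2/2$. Hence $v$ strictly increases along nonconstant orbits. Either the orbit converges to a rest point, or $v\to\infty$ and the shape tends to a vertex.

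### Rest points

Each central configuration $c$ gives two rest points $c^\pm$, with $r=0$, $P=0$ and $v=\pm\sqrt{2V(c)}$. Put $\nu=f(c)\sqrt{2V(c)}$. At $c^+$ the eigenvalue in the $r$ direction is $\nu$. Each eigenvalue $\kappa V(c)$ of the Hessian of $V$ in the kinetic metric contributes the two eigenvalues
$$\nu\,\frac{-1\pm\sqrt{1+8\kappa}}4 .$$
At $c^-$ all signs are reversed. The following values are classical [SM, M1].

* At a Lagrange point, which is a global minimum of $V$, we have $\kappa_1,\kappa_2>0$ and $\kappa_1+\kappa_2=3$.
* The Euler point is the only critical point of $V$ on arc $k$. There $\kappa=3+2\chi_k$ along the arc and $\kappa=-\chi_k$ across it.

Here, if $d_i,d_j$ are the distances from the middle body $k$ to bodies $i,j$, scaled so that $d_i+d_j=1$, then
$$\chi_k=\frac{m_i(1+d_i^{-1}+d_i^{-2})+m_j(1+d_j^{-1}+d_j^{-2})}{m_i+m_j+m_k(d_i^{-2}+d_j^{-2})}.\tag{2}$$

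The Euler point *spirals* if $\chi_k>1/8$. Its eigenvalues across the arc at $c^+$ are then $-\nu/4\pm i\beta$ with $\beta>0$. By (2), $\chi_k>1$ whenever $m_k$ is a smallest mass, so at least one Euler point spirals.

Let $L$ be the Lagrange point of the positive octant, and $E_k$ the Euler point on its edge in $C_k$. All rest points are hyperbolic, and:

* $W^u(L^+)$ has dimension 3 and is transverse to $\{r=0\}$;
* $W^u(L^-)$ is a surface in $\{r=0\}$;
* $W^s(E_k^+)$ is a hypersurface in $\{r=0\}$;
* $W^u(E_k^+)$ is a surface of collinear orbits.

### Two standard tools

**Passages** [Sh, De]. Let $O$ be a hyperbolic rest point and $\Sigma,\Pi$ local sections of the flow. Let $p$ and $q$ range over compact subsets of $\Sigma\cap W^s(O)$ and $\Pi\cap W^u(O)$. For all large $T$ there is an orbit segment from $\Sigma$ to $\Pi$, continuous in $(p,q,T)$, of duration $T+O(e^{-cT})$. Its first half is within $O(e^{-cT})$ of the forward orbit of $p$, and its second half is within $O(e^{-cT})$ of the backward orbit of $q$. The constants are uniform and $c>0$.

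This is the solution of Shilnikov's boundary value problem near $O$, extended to the two sections. We call it the *passage with data* $(p,q,T)$.

**Transverse equations.** Suppose a reflection of $\hat S$ is a symmetry of (1), and let $e$ be the linear form that it negates. Then $z=(e(s),e(\dot s))$ is a regular defining function of an invariant submanifold. So along *every* orbit,
$$\dot z=Nz,\tag{3}$$
where $N$ is a smooth matrix function on phase space. Along orbits in $\{z=0\}$, equation (3) is the transverse variational equation.

## 3. Turning back near an Euler configuration

A *connection* is an orbit $\gamma$ in $\{r=0\}$ from $L^+$ or $L^-$ to an Euler rest point $E^+$. It is not collinear.

Take a section $\Sigma$ through a point of $\gamma$. Choose analytic coordinates $(y,u,r)\in\mathbb R^2\times\mathbb R\times\mathbb R$ on it in which the local sheet of $W^s(E^+)$ is $\{u=r=0\}$. The neighbouring orbits in $\{r=0\}$ that leave the same Lagrange rest point cut $\Sigma$ in an analytic arc $c(x)$, with $c(0)=0$. Call $\gamma$ *crossing* if $u(c(x))$ changes sign at $x=0$.

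Call an embedded analytic arc $b(\xi)$ in $\mathbb C$ *skew* if $\operatorname{Im}b$ changes sign at $\xi=0$ and the germ of the arc at $b(0)$ is not invariant under conjugation.

**Lemma 1.** *If $b$ is skew, then $(\xi,\xi')\mapsto b(\xi)-\overline{b(\xi')}$ has an isolated zero of index $\pm1$ at the origin.*

*Proof.* The function $\operatorname{Im}b$ is a local homeomorphism, so we can reparametrize the arc as $g(\lambda)+i\lambda$. The map becomes $(g(\lambda)-g(\lambda'),\lambda+\lambda')$. Distinct analytic germs meet only at their base point. Hence the odd function $g(\lambda)-g(-\lambda)$ has an isolated zero at $0$, where it changes sign. ∎

**Lemma 2.** *Let $E^+$ lie over $C_k$, and let $j\in\{0,1,2,3\}$. There is an $R_j$-invariant section $\Pi\subset\{r>0\}$ with coordinates $(w,z)\in\mathbb C^2$ such that:*

* *$R_j$ acts by conjugation, and $z$ is $s_k+i\dot s_k$ or $\dot s_k+is_k$;*
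* *a sheet of $W^u(E^+)$ meets $\Pi$ in an arc $(b(\xi),0)$ with $b$ skew.*

*If $j\in\{0,k\}$, then $\xi=0$ is the homothetic Euler orbit. Otherwise $\Pi\subset\{s_j=0\}$, $\operatorname{Re}z=s_k$, and the orbits of the arc have their first binary collision on $\Pi$.*

*Proof.* Let $\theta$ be kinetic arclength along the equator, measured from the Euler point. In the time $r^{-3/2}dt$, collinear motions satisfy
$$\theta''+\tfrac12v\theta'=V_\theta,\qquad \theta V_\theta>0\ \text{ for }\theta\ne0 .$$
Hence every nonhomothetic orbit of $W^u(E^+)$ has $\theta\theta'>0$ until its first binary collision.

For $j\in\{0,k\}$, take $\Pi\subset\{v=0\}$ through the turning point of the homothetic orbit, and put $w=\theta+i\theta'$. Take $z=s_k+i\dot s_k$ if $j=0$, and $z=\dot s_k+is_k$ if $j=k$. The arc passes from the third quadrant to the first, so it is skew.

Now let $j\notin\{0,k\}$. Consider the open interval of orbits in $W^u(E^+)\cap\{r>0\}$ that move toward $C_j$. Each has a collision in finite time. Indeed, at negative energy one mutual distance is bounded, so the length of the configuration has second derivative bounded above by a negative constant. The collision is binary, since the shape moves away from the Euler point.

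The first collision points form an injectively immersed analytic curve in the half-plane $w=r+iv$, $r>0$.

At one end of the interval, the orbits approach a branch of $W^u(E^+)\cap\{r=0\}$. At the other end, they follow the homothetic orbit and then a collinear branch of $W^u(E^-)$. Both branches reach the vertex in finite regularized time, because $|dv/d\theta|\le\sqrt{V/2}$ is integrable. So the curve is properly embedded. Its ends are points $iv_1$ and $iv_2$ with
$$v_1>v(E^+),\qquad v_2>-v(E^+).$$
If any germ of the curve were invariant under conjugation, the whole curve would be, by analytic continuation. This is impossible, because $-v_1\notin\{v_1,v_2\}$.

It remains to find a change of sign of $v$ on the curve. Near the first end, $v>0$. Let $\Delta$ be the distance from the third body to the centre of mass of the colliding pair. It is a concave function of physical time, and at the collision $v$ has the sign of $d\Delta/dt$. An orbit close to the homothetic one has $d\Delta/dt<0$ before its first collision. Hence $v<0$ near the second end.

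Take $\Pi\subset\{s_j=0\}$ through a point where $v$ changes sign, with $z=s_k+i\dot s_k$. ∎

Now fix a crossing connection to a spiraling $E^+$, and fix $j$. Put $T_n=T_*+2\pi n/\beta$, with $T_*$ to be chosen. For
$$h=(x,\rho,y,\xi,t)\in\mathbb R^6,$$
with all coordinates except $\rho$ small, let $X_h$ be the passage near $E^+$ with data $\big((y,0,0),\,(b(\xi),0),\,T_n+t\big)$. Denote its initial point by $e_h\in\Sigma$ and its final point by $(w_h,z_h)\in\Pi$.

As $n\to\infty$ we have, uniformly,
$$e_h\to(y,0,0),\qquad \log r(e_h)=-\nu T_n+O(1),\qquad w_h\to b(\xi),\tag{4}$$
$$e^{\nu T_n/4}z_h\to Z(y,\xi,t)=M(\xi)\big[e^{(-\nu/4+i\beta)t}e^{i\beta T_*}\zeta(y)\big].\tag{5}$$
Here $\zeta(y)\neq0$, $M(\xi)$ is an invertible real-linear map, and both are continuous.

To see this, note that at time $\tau$ a passage of duration $T$ is within $C(e^{-c\tau}+e^{-c(T-\tau)})$ of $E^+$. Integrating $\dot r/r=fv$ gives the middle statement of (4).

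For (5), choose a linear coordinate in which the matrix $N_0=N(E^+)$ of (3) is multiplication by $-\nu/4+i\beta$. Conjugation by $e^{\tau N_0}$ preserves norms, and $N-N_0$ obeys the integrable bound above. If $\mathcal F$ is the evolution operator of (3), it follows that
$$e^{-N_0T/2}\mathcal F(T/2,0)\qquad\text{and}\qquad\mathcal F(T,T/2)e^{-N_0T/2}$$
converge to invertible maps that depend only on $y$ and on $\xi$, respectively. Finally, $z\ne0$ on $\gamma$. This proves (5).

The curve $t\mapsto Z(0,0,t)$ is a linear image of a logarithmic spiral. Choose $T_*$ so that $Z(0,0,0)$ is real and positive. The curve is then skew. It crosses the real axis transversally, and an invariant germ would make the whole spiral invariant under conjugation, which reverses its sense of winding.

A *source* is a family of points $a=a_n(h)\in\Sigma$, continuous in $h$ and possibly in further parameters, such that
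$$a_n(h)\to c(x),\qquad |\log r(a_n(h))-\rho+\nu T_n|\le C\quad\text{for large }n.\tag{6}$$
We require this uniformly in the parameters and for $\rho$ in any bounded interval, with $C$ independent of the interval.

For two sources $a,a'$, define the *mismatch* $F(h,h')\in\mathbb R^{12}$ to consist of:

* the $(y,u)$-components of $a-e_h$, and $\log r(a)-\log r(e_h)$;
* the same four numbers for $a'$ and $h'$;
* $w_h-\overline{w_{h'}}$ and $e^{\nu T_n/4}(z_h-\overline{z_{h'}})$.

If $F=0$, then $X_h$ followed by the time-reversed segment $R_jX_{h'}$ is an orbit from $a$ to $R_ja'$. We compare $F$ with
$$F_0=\Big(c(x)-(y,0),\ \rho,\ c(x')-(y',0),\ \rho',\ b(\xi)-\overline{b(\xi')},\ Z(y,\xi,t)-\overline{Z(y',\xi',t')}\Big).$$
Let $Q$ be the box in which $|\rho|,|\rho'|\le K$ and all other coordinates are at most $\delta$ in absolute value.

**Proposition 3.** *Choose $\delta$ small, then $K$ large, then $n$ large. Then $\deg(F_0,Q,0)=\pm1$, and at each point of $\partial Q$ the segment from $F$ to $F_0$ misses $0$. At zeros of $F$, all coordinates except $\rho,\rho'$ tend to $0$ as $n\to\infty$. These statements are uniform in the parameters of the sources.*

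*Proof.* Replace $Z(y,\xi,t)$ by $Z(\lambda y,\lambda\xi,t)$, for $0\le\lambda\le1$. Throughout this homotopy the origin is the only zero of $F_0$ in $Q$. At $\lambda=0$ the map is a product of maps of index $\pm1$, by the crossing hypothesis and Lemma 1.

By (4) and (6), the two logarithmic components of $F$ are $\rho+O(1)$ and $\rho'+O(1)$, with bounds independent of $K$. This settles the faces $|\rho|=K$ and $|\rho'|=K$.

The other ten components converge uniformly to those of $F_0$, which vanish together only when the other ten coordinates vanish. This settles the remaining faces and the last assertion. ∎

## 4. Three blocks and their concatenation

**Lemma 4.** *Let the masses be arbitrary and $\{i,j,k\}=\{1,2,3\}$. There is a crossing connection from $L^+$ to $E_k^+$ whose shape stays in the open lune $\Lambda=\{s_i>0,\ s_j>0\}$. In particular it is collision-free.*

*Proof.* The nonconstant orbits of $W^u(L^+)\cap\{r=0\}$ form a circle $\mathcal C$. On them $V\ge v^2/2>V(L)$, so their shapes avoid both Lagrange points of $\Lambda$.

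The double cover of $\overline\Lambda$ branched at these two points is an annulus. A thin collar of $\partial\Lambda$ therefore lifts to two disjoint collars. Choose $v_*$ larger than $v$ at every rest point, and so large that $v=v_*$ forces a shape in $\overline\Lambda$ into the collar.

Stop each orbit when it first reaches $\partial\Lambda$ or $v=v_*$. An orbit that is never stopped converges to $E_k^+$ or to an Euler rest point over $\partial\Lambda$. Let $\mathcal Z\subset\mathcal C$ be the set of orbits of the first kind. A lift of an orbit outside $\mathcal Z$ ends in one of the two collars. Call that collar its *label*.

The complement of $\mathcal Z$ is open, and the label is locally constant on it. Near a stopped orbit, this holds because $C_i$ and $C_j$ are crossed transversally and $v$ strictly increases. Near an orbit converging to an Euler point on $\partial\Lambda$, an orbit either stays close to that point or follows a branch of its unstable manifold. Such a branch lies over $C_i$ or $C_j$ and reaches $v_*$ in finite time. So the nearby orbit stays in the same collar until it is stopped.

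Near a point of $\mathcal Z$, an orbit with $u\neq0$ follows one of the two branches of $W^u(E_k^+)\cap\{r=0\}$ to $\partial\Lambda$. The sign of $u$ determines the branch, and hence the label. By analyticity, $\mathcal Z$ is finite or equals $\mathcal C$.

Suppose that no orbit of $\mathcal Z$ is crossing. If $\mathcal Z$ is finite, the label extends across it as a locally constant function. If $\mathcal Z=\mathcal C$, define the label by continuing every orbit along one fixed branch.

In both cases we obtain a locally constant label on the lifted orbits, and the deck transformation interchanges its two values. But the initial shapes wind once around $L$, so the lifted orbits form a connected double cover of $\mathcal C$. This is a contradiction. ∎

Choose $k$ so that $E_k$ spirals, take $\gamma$ from Lemma 4, and place $\Sigma$ close to $L^+$. Near $\gamma$, the surface $W^u(L^+)\cap\Sigma$ has coordinates $(x,r)$. Setting $r=e^{\rho-\nu T_n}$ gives a source.

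For each $j=1,2,3$, apply Proposition 3 with this source on both sides, and fix a large $n$. We obtain a box $Q_j$ and a mismatch $F_j$ of degree $\pm1$. Call this *block $j$*.

All segments $X_h$ of a block are collision-free, and a zero of $F_j$ gives an orbit with word $j$:

* If $j=k$, the segments meet only $C_k$. The orbit runs from the positive octant to its image under $\sigma_k$, so it crosses $C_k$ an odd number of times.
* If $j\ne k$, the segments meet only $C_k$ until they end on $C_j$. There $s_k>0$, by (5). The orbit therefore crosses $C_k$ an even number of times on each side of its single crossing of $C_j$.

All the source points lie in a compact rectangle
$$\mathcal P\subset W^u(L^+)\cap\Sigma\cap\{r>0\},$$
which can be taken as close to $\gamma\cap\Sigma$ as we wish.

**Stability of the blocks.** The blocks are now fixed compact families of finite orbit segments. Change the masses or the angular momentum slightly, and identify the nearby phase spaces compatibly with $\Gamma$. Odd elements of $\Gamma$ reverse the sign of $\omega$. Keep the points $e_h$ and $R_je_{h'}$, and follow the new flow forward, respectively backward, to $\Pi$.

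There is $\varepsilon_1>0$ with the following property. Suppose the change of flow is small enough and the source points are moved by less than $\varepsilon_1$. Then $F_j$ changes by less than $\min_{\partial Q_j}|F_j|$, and its zeros still give collision-free orbits with word $j$.

A *link* consists of a box $Q_*$, possibly a point, and continuous maps
$$F_*:\mathcal P^2\times Q_*\to\mathbb R^{\dim Q_*},\qquad a^\pm:\mathcal P^2\times Q_*\to\Sigma,$$
with three properties.

1. At $(p,p')\in\mathcal P^2$, the points $a^-$ and $a^+$ are within $\varepsilon_1$ of $p$ and $p'$.
2. There is a map on $Q_*$ of nonzero degree, independent of $(p,p')$, such that the segment joining it to $F_*$ misses $0$ on $\mathcal P^2\times\partial Q_*$.
3. Where $F_*=0$, a collision-free orbit with trivial word runs from $Ra^-$ to $a^+$. These orbits form a compact family.

**Proposition 5.** *Suppose that a link exists for the original flow or for a sufficiently small perturbation as above. If $\omega\ne0$, suppose that one exists for both signs of $\omega$. Then (P1) and (P2) hold for that flow. If $\omega=0$, so does (P3).*

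*Proof.* Represent the given class by a nonempty string $j_1\cdots j_{2m}$, with indices read cyclically. Take unknowns in $\prod_i(Q_{j_i}\times Q_*)$.

Give link $i$ the parameters $(p,p')$, where $p$ is the second source point of block $i$ and $p'$ is the first source point of block $i+1$. In the mismatches of these two blocks, replace $p$ and $p'$ by the points $a^-$ and $a^+$ of the link.

Deform all the mismatches linearly to the uncoupled maps. On the boundary of the product, some factor is on its own boundary, and the corresponding component does not vanish during the deformation. So the total degree is a product of nonzero integers, and the mismatches have a common zero.

Apply $\sigma_{j_1}\cdots\sigma_{j_{i-1}}$ to block $i$ and to link $i-1$. If $\omega\ne0$, use angular momentum $(-1)^{i-1}\omega$ in constructing these two pieces. The pieces join to form one collision-free orbit with word $j_1\cdots j_{2m}$. Its ends differ by a deck transformation, so it is periodic modulo rotation. This proves (P1).

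For (P2), approximate the sequence by periodic ones and take a diagonal limit of the unknowns. For (P3), use an open chain of blocks and keep its first and last source points on $W^u(L^+)$. The homothetic Lagrange orbit gives the empty word. ∎

## 5. Proof of Theorem B

We construct a link with $Q_*$ a point. As in [M2], it follows the parabolic Lagrange solution.

Use the time $r^{-3/2}dt$, and put $w=s'$ and $\Omega=\omega/\sqrt r$. The reduced equations are
$$r'=vr,\qquad v'=V-\tfrac12v^2-2r,\qquad Dw=\nabla V-\tfrac12vw-2\Omega\, iw,$$
with $v^2+\Omega^2+|w|^2=2V-2r$. Here $D$ is the covariant time derivative and $i$ is rotation by a right angle.

Define $\vartheta$ and $\varrho$ by
$$\sinh\vartheta=v/|\Omega|,\qquad \varrho=r(v^2+\Omega^2)=\omega^2\cosh^2\vartheta .$$
Then $\vartheta'=(V-2r)/\sqrt{v^2+\Omega^2}$. Put $X=(s-L,w)$ in a local chart. For small $X$ and $\varrho$, the energy relation expresses $v^2+\Omega^2$ and $r$ smoothly in terms of $(X,\varrho)$. Hence
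$$\frac{dX}{d\vartheta}=A(\vartheta)X+O\big((|X|+\varrho)|X|\big),\tag{7}$$
where the right side is a smooth function of $(X,\varrho,\tanh\vartheta,\operatorname{sech}\vartheta)$. The limits $A(\pm\infty)$ are hyperbolic, with stable dimension 2.

**Lemma 6.** *The equation $dX/d\vartheta=A(\vartheta)X$ has no nonzero solution that is bounded on $\mathbb R$.*

*Proof.* By reflection we may take $\omega>0$. Introduce the true anomaly $\varphi$ by $\tan(\varphi/2)=\sinh\vartheta$. The equation becomes
$$s_{\varphi\varphi}+2is_\varphi=\frac{Hs}{1+\cos\varphi},\qquad H=\operatorname{diag}(\kappa_1,\kappa_2),\quad|\varphi|<\pi .$$
This is the Euler–Lagrange equation of
$$\mathcal Q_H(s)=\int_{-\pi}^{\pi}\Big(|s_\varphi|^2-2\langle is_\varphi,s\rangle+\frac{\langle Hs,s\rangle}{1+\cos\varphi}\Big)d\varphi .$$
This form is continuous on $H^1_0(-\pi,\pi)$, by Hardy's inequality. By the eigenvalues in §2, a bounded solution has $s=o(\pi-|\varphi|)$ and $s_\varphi=o(1)$ at both ends. So it lies in $H_0^1$, and $\mathcal Q_H(s)=0$.

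We compare with the Kepler problem, in the spirit of [HLS]. For $H_1=\operatorname{diag}(3,0)$, the form $\mathcal Q_{H_1}$ is a positive multiple of the second variation of the Kepler action at a parabola $q_0$, for variations $q_0(1+s)$. Now
$$\int\Big(\tfrac12\Big|\frac{dq}{dt}\Big|^2+\frac1{|q|}\Big)dt\ \ge\ 2\sqrt2\ \operatorname{length}(\sqrt q).$$
Equality holds for $q_0$, and $\sqrt{q_0}$ is a straight line. Each arc of $q_0$ therefore minimizes the action among nearby paths, so $\mathcal Q_{H_1}\ge0$. Replacing $s$ by $is$ gives $\mathcal Q_{H_2}\ge0$ for $H_2=\operatorname{diag}(0,3)$.

Since $\mathcal Q_H=\frac{\kappa_1}3\mathcal Q_{H_1}+\frac{\kappa_2}3\mathcal Q_{H_2}$, both forms vanish at $s$. So $s$ solves both Euler–Lagrange equations. Subtracting them gives $(H_1-H_2)s=0$, and hence $s=0$. ∎

By Lemma 6, the linear equation has an exponential dichotomy on $\mathbb R$ [Pa]. The contraction principle then gives the following, with constants independent of the interval. On any interval $[\vartheta_0,\vartheta_1]$ on which $\varrho$ is small, equation (7) has a unique small solution with prescribed small stable component at $\vartheta_0$ and unstable component at $\vartheta_1$. It depends continuously on these data. The same uniqueness holds on half-lines.

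We may assume that $\mathcal P$ was chosen close enough to $L^+$ for this to apply. Given $(p,p')\in\mathcal P^2$, define $\vartheta_0<0<\vartheta_1$ by
$$\omega^2\cosh^2\vartheta_0=(rv^2)(p),\qquad \omega^2\cosh^2\vartheta_1=(rv^2)(p').$$
Prescribe the stable component of $Rp$ at $\vartheta_0$, and the unstable component of $p'$ at $\vartheta_1$.

As $\omega\to0$, we have $\vartheta_0\to-\infty$ and $\vartheta_1\to\infty$. Translate $\vartheta_0$ to $0$. Every limit of our solutions is then a small solution of the zero angular momentum equation on $[0,\infty)$, with the same initial $\varrho$ and stable component as $Rp$. By uniqueness it is the orbit of $Rp$.

Thus the initial point tends to $Rp$, uniformly on $\mathcal P^2$. In the same way, the final point tends to $p'$. Small time shifts put these points on $R\Sigma$ and $\Sigma$. The shape stays near $L$, so the orbit is collision-free with trivial word.

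This is a link for all small $\omega\neq0$. Proposition 5 now proves Theorem B. ∎

## 6. Links at zero angular momentum

Suppose that $\tilde\gamma$ is a crossing connection from the *collapsing* rest point $L^-$ to a spiraling Euler rest point $E^+$ over $C_l$. Let $\tilde\Sigma$ and $\tilde c$ be its section and arc. We apply §3 to $\tilde\gamma$ with $j=0$. In this section $\nu$ and $T_n$ refer to $E^+$, and $\nu_L$ is the rate at $L$.

For $p\in\mathcal P$ we have $Rp\in W^s(L^-)$ and $r(p)>0$. Take the passage near $L^-$ from $R\Sigma$ to $\tilde\Sigma$ with data
$$\big(Rp,\ \tilde c(x),\ T_L\big),\qquad \nu_LT_L=\nu T_n-\rho .\tag{8}$$
Along it, $\log r$ decreases by $\nu_LT_L+O(1)$. Its final point is therefore a source with parameter $p$. Its initial point, which we call $Ra^-$, tends to $Rp$ as $n\to\infty$. Define a second source and a point $a^+$ from $p'$ in the same way.

Proposition 3 gives properties 1 and 2 of a link. A zero of the mismatch gives two *half-orbits*, from $Ra^-$ and from $Ra^+$ to $\Pi$. The first, followed by the reverse of the second, is an orbit from $Ra^-$ to $a^+$. For large $n$, each half-orbit stays near the shape $L$, then follows $\tilde\gamma$, and then follows the homothetic Euler orbit.

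It remains to verify property 3. We also allow $\tilde\gamma$ to have a collision, in the following situation.

If $m_1=m_2$, the reflection $s_1\leftrightarrow s_2$ is a symmetry, and its fixed set consists of the isosceles motions. Put
$$\eta=(s_1-s_2,\ \dot s_1-\dot s_2).$$
It satisfies an equation of the form (3).

> **(H)** $m_1=m_2$, the points $E_1$ and $E_3$ spiral, and there is an isosceles connection $\tilde\gamma$ from $L^-$ to an Euler rest point over $C_3$ with exactly one binary collision. Let $J_\pm$ be nonzero solutions of the $\eta$-equation along $\tilde\gamma$ that tend to $0$ as $\tau\to\pm\infty$. Then $J_+$ and $J_-$ are independent, and the first component of $J_+$ is nonzero at the collision.

Under (H) the connection is automatically crossing. Indeed, the antisymmetric tangent directions of $W^u(L^-)$ and $W^s(E^+)$ are $J_-$ and $J_+$, so these manifolds meet transversally in $\{r=0\}$.

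**Proposition 7.** *Suppose that there is a collision-free crossing connection from $L^-$ to a spiraling Euler rest point, or that (H) holds. Then (P1), (P2) and (P3) hold at zero angular momentum for the given masses and all nearby masses.*

*Proof.* We claim that, for large $n$, all half-orbits at zeros of the mismatch are collision-free, and their words have the form $g\,l^m$ with one fixed $g\in G$.

The claim implies property 3. The full orbit has word $g\,l^{m'}g^{-1}$ for some $m'$. It begins and ends in the same octant, so $m'$ is even and the word is trivial.

If $\tilde\gamma$ is collision-free, the claim follows from continuity.

Now assume (H), and build the blocks with $k=1$. The connection to $E_1^+$ is not isosceles, so we can arrange that $\eta\ne0$ on $\mathcal P$. Place $\tilde\Sigma\subset\{s_1+s_2=0\}$ at the collision of $\tilde\gamma$. The sign of $s_1-s_2$ on $\tilde\Sigma$ determines on which side of the collision a nearby orbit passes. We must show that this quantity is nonzero, with the same sign for all our half-orbits.

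By §2, the $\eta$-equation is a saddle at both rest points. Its contraction rate at $L^-$ is smaller than $\nu_L$, because $\kappa<3$ there. Its expansion rate at $E^+$ is larger than $\nu$, because $\kappa>3$ there.

Use eigencoordinates $(\eta_s,\eta_u)$ near $L^-$. In a small neighbourhood of $L^-$, each of the half-cones $\pm\eta_s>|\eta_u|$ is backward invariant, and their complement is forward invariant and expanding.

Along the orbit of $Rp$, the vector $\eta$ is nonzero and tends to $0$. After a fixed time it therefore lies in one of the half-cones. Since $\mathcal P$ is connected, this is the same half-cone $\mathcal K$ for all $p$. For large $n$, the passages (8) also have $\eta\in\mathcal K$ at that time, with $|\eta|$ bounded below. Consequently, on $\tilde\Sigma$,
$$|\eta|\ge c\,e^{-\nu_LT_L}\ge c'e^{-\nu T_n}.\tag{9}$$

Take any sequence of half-orbits at zeros of the mismatch, with $n\to\infty$. By Proposition 3, their points on $\tilde\Sigma$ converge to $\tilde\gamma$. Pass to a subsequence along which $\eta/|\eta|$ converges there to a vector $e$.

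Suppose that $e$ is not parallel to $J_+$. Its forward transport along $\tilde\gamma$ then enters the expanding cone near $E^+$. So along the half-orbits, $|\eta|$ grows by a factor of at least $c\,e^{\nu'T_n}$ before reaching $\Pi$, for some $\nu'>\nu$. Together with (9), this contradicts the boundedness of $\eta$ on $\Pi$. Hence $e=\pm J_+/|J_+|$.

Since $J_+$ is independent of $J_-$, its backward transport enters one of the half-cones near $L^-$, and that of $-J_+$ enters the other. By backward invariance, only the sign that leads to $\mathcal K$ is possible.

So $e$ does not depend on the sequence, and its first component is nonzero by (H). This proves the claim.

Finally, fix $n$ and perturb the masses. Continue the segments from the same initial points, as was done for the blocks. Properties 1 and 2 persist by compactness. Zeros of the perturbed mismatch lie near zeros of the original one, so property 3 persists as well. Now apply Proposition 5. ∎

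## 7. Proof of Theorem A

We verify (H) for the masses $(\frac12,\frac12,\varepsilon)$ with $\varepsilon$ small. The connection itself appears in Simó's study of the isosceles problem [Si]. We give a direct proof of its existence, which also supplies the bounds needed for $J_\pm$.

The point $E_3$ spirals because $m_3$ is the smallest mass. For $E_1$, place the heavy bodies at $\pm1$. As $\varepsilon\to0$, the distance $X>1$ of the light body from the origin tends to the root of
$$X/4=(X-1)^{-2}+(X+1)^{-2}.$$
This root exceeds 2, so $d_3>1/3$ in (2). Thus $\lim\chi_1>2/11>1/8$, and $E_1$ spirals.

### The limit problem

In this section dots denote physical time. Put $\mathbf x=(q_2-q_1)/2$ and $\mathbf y=q_3-(q_1+q_2)/2$, viewed as complex numbers. We consider solutions with zero energy and zero angular momentum.

At $\varepsilon=0$ we may take $\mathbf x=x(t)=(3|t|/4)^{2/3}$. Isosceles motions $\mathbf y=iy$ and their antisymmetric variations $\delta\mathbf y=b\in\mathbb R$ satisfy
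$$\ddot y=-\frac{y}{(x^2+y^2)^{3/2}},\qquad \ddot b=\frac{2x^2-y^2}{(x^2+y^2)^{5/2}}\,b .$$
Let $y_\mu$ be the solution with $y(0)=1$ and $\dot y(0)=\mu$, and put $\mathcal A=y\dot b-b\dot y$.

**Lemma 8.** *There is $\mu_0\in(0,1)$ such that $y_{-\mu_0}/x\to-\sqrt3$ and $y_{\mu_0}/x\to0$ as $t\to\infty$.*

**Lemma 9.** *Along either of these two solutions, every nonzero variation with $b/x\to0$ as $t\to\infty$ satisfies $b(0)\mathcal A(0)<0$.*

For $t>0$, put
$$\sigma=\log x,\qquad Y=y/x,\qquad B=b/x,\qquad D=\sqrt{1+Y^2}.$$
The equations become
$$Y_{\sigma\sigma}+\tfrac12Y_\sigma=\tfrac12\Psi'(Y),\qquad \Psi=\frac{Y^2}2+\frac8D-\frac{11}2=\frac{(D-2)^2(D+4)}{2D},\tag{10}$$
$$B_{\sigma\sigma}+\tfrac12B_\sigma=h(Y)B,\qquad h=\frac12+\frac{4(2-Y^2)}{D^5}>0.\tag{11}$$
Equation (10) has Lagrange saddles at $Y=\pm\sqrt3$ and an Euler sink at $Y=0$. Put
$$W=-Y_\sigma=Y-2\dot y\sqrt x .$$
The quantity $W^2-\Psi$ decreases along orbits of (10).

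**The two lemmas imply (H).** The reduced equations are regular in $\varepsilon$ at $\varepsilon=0$ in both of the regions we need.

* Near the collision $\mathbf x=0$, $|\mathbf y|=1$, use Levi-Civita's regularization.
* Elsewhere, use $\mathbf y/\mathbf x$ as the variable and $\log|\mathbf x|$ as the time. The two conservation laws determine $\dot{\mathbf x}$, and we obtain an autonomous equation that is analytic in $\varepsilon$.

By (10) and (11), the rest points are hyperbolic at $\varepsilon=0$. So compact pieces of their stable manifolds depend $C^1$-continuously on $\varepsilon$.

For small $\varepsilon$, the Lagrange separatrix therefore still issues from a collision, with $\dot y(0)=-\mu_0(\varepsilon)$ close to $-\mu_0$. The solution with $\dot y(0)=+\mu_0(\varepsilon)$ still tends to the Euler sink. By time reversal, this second solution comes from a collapsing Lagrange rest point. After applying an element of $\Gamma$, it is the required connection $\tilde\gamma$. It has exactly one collision.

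At $\varepsilon=0$, Lemma 9 gives $b(0)\mathcal A(0)<0$ for $J_+$. Time reversal preserves $b(0)$ and reverses the sign of $\mathcal A(0)$, so $b(0)\mathcal A(0)>0$ for $J_-$. Hence $J_+$ and $J_-$ are independent, and $\mathcal A(0)\neq0$ for $J_+$. Both facts persist for small $\varepsilon$.

For $\varepsilon>0$, $\mathcal A$ is a nonzero multiple of the variation of the angular momentum of $\mathbf y$. It is therefore a nonzero multiple of the variation of the angular momentum of the colliding pair. At the collision, the latter is a nonzero multiple of the transverse displacement in the regularizing coordinate, which is the first component of $J_+$. So (H) holds.

### Proof of Lemma 8

Consider the branch of the stable manifold of the saddle $Y=-\sqrt3$ on which $W>0$. It is a graph $W=W_*(Y)$, with
$$W_*^2=\Psi+S,\qquad S(Y)=\int_{-\sqrt3}^YW_* .\tag{12}$$
Since $\Psi\ge0$, the graph extends over all $Y>-\sqrt3$. Its initial slope is $(1+\sqrt{19})/4$, which lies strictly between $4/3$ and $3/2$.

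We will use
$$\Psi''=1+8(2Y^2-1)/D^5 .$$
As a function of $Y^2$, this increases on $[0,3/2]$ and decreases afterwards. It is always less than 3, and it equals $9/4$ at $Y^2=3$.

**Upper bounds.** We have $\Psi\le\frac32(Y+\sqrt3)^2$. Comparison in the equation $S'=\sqrt{\Psi+S}$ gives $S\le\frac34(Y+\sqrt3)^2$. Since also $\Psi\le5/2$ on $[-\sqrt3,0]$,
$$W_*^2\le19/4\quad\text{for }Y\le0.\tag{13}$$

On $[0,1/\sqrt3]$, convexity in $Y^2$ gives $1/D\le1-0.4Y^2$. As long as $W_*\le2.3$ on this interval, (12) yields
$$W_*^2\le4.75+2.3Y-2.7Y^2<5.25<2.3^2 .$$
Moreover,
$$(W_*-Y)'=-\frac{\frac12(W_*-Y)+4Y/D^3}{W_*},$$
which is negative when $W_*>Y>0$. Hence
$$W_*\le2.3\ \text{ for }|Y|\le1/\sqrt3,\qquad W_*\le Y+\tfrac74\ \text{ for }Y\ge1/\sqrt3 .\tag{14}$$

**A lower bound.** Put $u=(Y^2+\frac45)^{-1/2}$ and
$$
\ell(Y)=\begin{cases}
\frac43(Y+\sqrt3),&-\sqrt3\le Y\le-0.4,\\
2.1+0.8Y,&-0.4<Y\le0,\\
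2.1,&0<Y\le1,\\
Y+\frac83Yu^3,&Y>1.
\end{cases}
$$
Let $S_0(Y)=\int_{-\sqrt3}^Y\ell$. Then $S_0(-0.4)=1.1829\ldots$, $S_0(0)=1.9589\ldots$ and $S_0(1)=4.0589\ldots$. We check that $\mathcal E=\Psi+S_0-\ell^2\ge0$ on each of the four intervals.

1. On the first interval, $\mathcal E=\Psi-\frac{10}9(Y+\sqrt3)^2$. This function and its derivative vanish at the left end. It is first convex and then concave, and it exceeds $0.03$ at the right end.
2. On the second interval, $\mathcal E''=\Psi''-0.48<0$. The values at the two ends exceed $0.02$ and $0.04$.
3. On the third interval, $\mathcal E$ is first concave and then convex, with inflection point below $3/4$. We have $\mathcal E(0)>0$, $\mathcal E(3/4)>0.3$ and $\mathcal E'(3/4)=-0.222$. The tangent line at $3/4$ gives positivity on the convex part. Positivity on the concave part follows.
4. On the fourth interval, $S_0=\frac12Y^2+\frac{11}2+d-\frac83u$, where $d=0.046\ldots>0$. Using $1/D\ge u-u^3/10$, we get
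$$\mathcal E\ge d+u^3\Big[\tfrac{52}{15}-\tfrac{64}9\big(u-\tfrac45u^3\big)\Big]>0,$$
because $u-\frac45u^3<0.44$.

Comparison now gives $S\ge S_0$. Hence
$$W_*\ge\ell>Y,\qquad\liminf_{Y\to\infty}(W_*^2-Y^2)\ge d>0 .\tag{15}$$

By (14), $Y\to\infty$ corresponds to $t\to0$. By (15), $y$ is decreasing while it is positive, and it is concave there. So $y$ has a finite positive limit at $t=0$, which we scale to 1. The separatrix is then $y_{-\mu_0}$ for some $\mu_0\ge0$.

If $\mu_0=0$, then $W_*-Y=O(t\sqrt x)=O(Y^{-2})$, which contradicts (15). So $\mu_0>0$.

**The bound $\mu_0<1$.** Suppose that $\mu_0\ge1$. Then $y$ reaches 0 at a time $t_c\le1$, with a speed $v_c$ satisfying $v_ct_c\ge1$. Until then $x<5/6$, so
$$v_c^2\ge1+2\int_0^1\frac{y\,dy}{(y^2+25/36)^{3/2}}>1.86 .$$
It follows that
$$W_*(0)^3=6v_c^3t_c\ge6v_c^2>11>(19/4)^{3/2},$$
which contradicts (13).

**The solution $y_{\mu_0}$.** While $Y\ge\sqrt3$, we have $\ddot y\le-\frac{3\sqrt3}8y^{-2}$. Since $\mu_0^2/2<3\sqrt3/8$, the function $y$ stays bounded during this time. So $Y$ cannot remain at least $\sqrt3$ forever.

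It follows that $W$ cannot vanish at a point with $Y>\sqrt3$, since $Y$ would increase from then on. By the sign of $\Psi'$, $W$ also cannot decrease to 0 while $0<Y<\sqrt3$.

For large $Y$ we have $W<Y<W_*$, so the orbit lies below the separatrix. It therefore either tends to the sink or turns back at a point of $(-\sqrt3,0)$. In the second case, the decrease of $W^2-\Psi$ traps it, and it again tends to the sink. ∎

In particular, during their first descent both solutions of Lemma 8 satisfy the bounds (14).

### Proof of Lemma 9

Since $h>0$, a nonzero solution of (11) with $BB_\sigma\ge0$ at some time cannot tend to 0. So we may assume that $B>0$ and $p:=-B_\sigma/B>0$ for all $\sigma$.

It is enough to show that $\mathcal A(0)<0$. Indeed $b(0)\geq0$, and $b(0)=0$ would give $\mathcal A(0)=\dot b(0)>0$. Suppose then that $\mathcal A(0)\ge0$.

During the first descent, while $Y>0$, put
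$$q=\frac WY-p=\frac{3t\,\mathcal A}{2by}.$$
Equations (10) and (11) give
$$q_\sigma=\frac{12}{D^5}-\frac q2+\frac{2W}Yq-q^2 .$$
We claim that $q>\bar q:=2/(YD^4)$ for $Y\ge1/\sqrt3$.

As $t\to0$, we have $\bar q\sim2x^5$. If $\mathcal A(0)>0$, then $q\ge ct$ for small $t$, which is larger. If $\mathcal A(0)=0$, then $b(0)>0$, and $\dot{\mathcal A}=3x^2yb/(x^2+y^2)^{5/2}$ gives $q\sim\frac{24}7x^5$. So the claim holds for small $t$.

At a point with $Y\ge1/\sqrt3$ where $q=\bar q$, we have
$$\frac{YD^2}{\bar q}(q-\bar q)_\sigma=6Y^2D-\tfrac12YD^2-W(3Y^2-1)-\frac2{D^2}.$$
Use $6D\ge4.24(1+Y)$, $W\le Y+\frac74$ and $2/D^2\le\frac32$. The right side is then at least
$$Y(0.74Y^2-1.01Y+0.5)+0.25 .$$
This is positive, since the quadratic has negative discriminant. The claim follows.

At $Y=1/\sqrt3$, the claim and (14) give
$$p<\sqrt3\,(2.3-\tfrac98)<2.04 .$$

Now $p_\sigma=p^2-\frac12p-h$. For $|Y|\le1/\sqrt3$ we have $h>3.7$. For $0<p\le2.04$ we have $p^2-\frac12p<3.15$. So $p$ decreases at a definite rate while the orbit is in this interval, and the orbit must leave it.

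If the orbit turned back inside the interval, the decrease of $W^2-\Psi$ would trap it there. So it crosses the interval monotonically, with $0<W\le2.3$.

On each half of the interval,
$$\int h\,dY=\frac72+\frac1{2\sqrt3}>3.78 .$$
On the first half, $p$ therefore decreases by more than $(3.78-3.15/\sqrt3)/2.3>0.85$. Hence $p<1.2$ at $Y=0$.

On the second half, $p^2-\frac12p<0.84$. So $p$ decreases by more than $(3.78-0.84/\sqrt3)/2.3>1.4$. This contradicts $p>0$. ∎

Thus (H) holds for all small $\varepsilon>0$, and Proposition 7 proves Theorem A. ∎

## 8. Proof of Theorem C

If there is no exceptional solution, then no nonconstant orbit of $W^u(L^-)$ converges to a Lagrange rest point, and every connection from $L^-$ is collision-free. Theorem C therefore follows from Proposition 7 and the next result, which holds for all masses.

**Proposition 10.** *If no nonconstant orbit of $W^u(L^-)$ converges to a Lagrange rest point, then there is a crossing connection from $L^-$.*

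*Proof.* Put $v_L=v(L^+)$. For $|c|<v_L$, the map $(s,P)\mapsto(s,P/|P|)$ identifies the level $N_c=\{r=0,\ v=c\}$ with the unit tangent bundle of $\hat S$. This manifold is $\mathbb{RP}^3$, so rational linking numbers are defined in it. The flow identifies these levels with each other.

Let $\mathcal L=W^u(L^-)\cap N_0$, an oriented loop homotopic to a fibre. Let $\iota=\sigma_1\sigma_2\sigma_3$ be the antipodal map. The loops $R\mathcal L$ and $\iota R\mathcal L$ are the traces on $N_0$ of the stable manifolds of $L^+$ and $\iota L^+$. By hypothesis they miss $\mathcal L$. Put
$$m=\operatorname{lk}(\mathcal L,\ R\mathcal L+\iota R\mathcal L).$$

Let $\phi$ be the fibre over $L$. Since $\iota$ reverses the orientation of $\hat S$, the cycle $\phi+\iota\phi$ bounds the cylinder of fibres over a meridian from $L$ to $-L$. Up to sign, its linking number with a loop is therefore the winding number of the loop's shape about the axis through $\pm L$.

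*The number $m$ is odd.* Deform $\mathcal L$ generically to the loop of outward normals along a small circle around $L$. Both $R$ and $\iota R$ are involutions of $N_0$ without fixed points. So crossings of $\mathcal L$ with either of its images occur in pairs, and $m$ changes by even integers. For the final loop, the two images can be shrunk to $\phi$ and $\iota\phi$ without meeting it. This gives $m=\pm1$ for that loop.

*The number $m$ is a winding number.* Flow the original loops to a level $c$ just below $v_L$. The two stable traces then lie over very small neighbourhoods of $\pm L$, and over these neighbourhoods they are homotopic to $\phi$ and $\iota\phi$. By hypothesis and compactness, the shape of the image of $\mathcal L$ avoids fixed neighbourhoods of $\pm L$ at all levels near $v_L$. Its winding number about the axis is therefore $\pm m$.

Above the level $v_L$, no shape equals $\pm L$. So this odd winding number is preserved from then on.

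Suppose now that there is no crossing connection. The branches of $W^u(E^+)\cap\{r=0\}$ have $v\to\infty$, so the set of points of $\mathcal L$ that converge to a given Euler rest point is closed. By analyticity it is finite or all of $\mathcal L$.

If it is all of $\mathcal L$, the loop shrinks to that rest point, and its winding number is 0.

Otherwise the loop touches the Euler stable manifolds at finitely many points, each from one side. Push it slightly off them, at a level just above $v_L$. Then $v\to\infty$ along every orbit of the perturbed loop. After a long time its shape lies near a single vertex, and again its winding number is 0.

Both cases contradict the oddness of $m$. ∎
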